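\documentclass[11pt]{amsart}
\usepackage[a4paper]{geometry}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem*{example*}{Example}
\theoremstyle{remark}
\newtheorem*{rem*}{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\F}{\mathbb F}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\X}{\mathcal X}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cH}{\mathcal H}
\newcommand{\x}{\mathbf x}
\newcommand{\y}{\mathbf y}
\newcommand{\w}{\mathbf w}
\newcommand{\s}{\mathbf s}
\newcommand{\h}{\mathbf h}
\newcommand{\kk}{\mathbf k}
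\newcommand{\bV}{\mathbf V}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fb}{\mathfrak b}
\newcommand{\fc}{\mathfrak c}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fq}{\mathfrak q}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Nr}{Nr}
\DeclareMathOperator{\agr}{agr}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\dist}{dist}

\title{On the image in the torus of Linnik points under polynomial maps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The primitive solutions of $x_1^2+x_2^2+x_3^2=n$, divided by $\sqrt n$, equidistribute on the unit sphere. We apply a polynomial map to these points, dilate by an arbitrarily large factor, and project to a torus. We determine exactly when the points from every spherical cap equidistribute there. This follows from an inverse theorem for Weyl sums of any degree on the sphere: if the average of $e^{2\pi iP}$ over the solutions exceeds $\exp(-c\log n/\log\log n)$ in absolute value, then the coefficients of $P$, taken modulo the equation of the sphere, are close to rationals of small denominator. For instance, $\sqrt2\,x_1x_2$ equidistributes modulo one. No splitting condition is imposed on $n$. The proof combines Linnik's action of ideals with the theory of approximate groups.
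\end{abstract}

\maketitle

\section{Introduction}

A basic problem of homogeneous dynamics is to describe how an expanding curve or surface in a Lie group is distributed modulo a lattice; see \cite{BF,KSS} for tori and nilmanifolds. Bersudsky \cite{Ber} asked what happens when the expanding object is replaced by a finite sample that becomes sparse on it. His model case is the set of $n$-th roots of unity dilated by $\rho_n$. He proved equidistribution in $\R^2/\Z^2$ when $\rho_n$ grows polynomially, and he found bad dilations of at most exponential size. Which dilations are bad is not known, and we do not settle this. We solve the corresponding problem one dimension higher, where the roots of unity are replaced by the Linnik points, the directions of the primitive integer vectors of length $\sqrt n$.

These points have no parametrization by an interval, so the methods of Weyl and van der Corput do not apply. The theorem of Duke \cite{Iw,Du,DS} and its effective forms handle phases that oscillate slowly or have a small period. In five or more variables the circle method handles all linear phases \cite{Ma}. The closest result of a dynamical nature is due to Khayutin \cite{Kh}. Using the joinings theorem of Einsiedler and Lindenstrauss \cite{EL}, he proved equidistribution of toral packets in the extension of $\mathrm{SL}_2$ by its standard representation, without a rate and assuming two fixed split primes. Joint equidistribution on products of quaternionic quotients has recently been obtained by analytic methods \cite{BBR,Kim,SEP}. We know of no earlier estimate on the two-sphere that is uniform over all phases of a given degree $D\ge2$.

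\subsection{Preliminaries to the main results}

Call $n\ge1$ \emph{admissible} if $n\not\equiv0,4,7\pmod 8$, and put
\[
\X=\X_n=\{\x\in\Z^3 : |\x|^2=n,\ \gcd(x_1,x_2,x_3)=1\}.
\]
By the theorems of Gauss and Siegel, $\#\X_n=n^{1/2+o(1)}$. Below, $n$ tends to infinity along an arbitrary infinite set of admissible integers.

A polynomial in three variables is \emph{reduced} if its degree in the third variable is at most one. On a sphere centred at the origin, every polynomial agrees with a unique reduced one, whose degree is no larger. We write $P_\kk$ for the coefficient of $x_1^{k_1}x_2^{k_2}x_3^{k_3}$ in $P$, and $|\kk|=k_1+k_2+k_3$.

Fix $D,d\ge1$. Let $\Phi_n:S^2\to\R^d$ be maps whose coordinates are reduced polynomials of degree at most $D$, with arbitrary real coefficients. The main example is $\Phi_n(\xi)=\rho_n\phi(g_n\xi)$, where $\phi$ is a fixed polynomial map, $g_n$ is a rotation and $\rho_n\to\infty$. Let $\pi:\R^d\to\T^d=\R^d/\Z^d$ be the projection. For a spherical cap $U$ of positive radius, possibly all of $S^2$, put
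\[
\mu_{n,U}=\frac1{\#(\X_n\cap\sqrt n\,U)}\sum_{\x\in\X_n\cap\sqrt n\,U}\delta_{\pi(\Phi_n(\x/\sqrt n))}.
\]
These measures \emph{equidistribute} if they converge weak-$*$ to Haar measure.

\begin{defn}
The sequence $\{\Phi_n\}$ is \emph{non-resonant} if for every $\h\in\Z^d\smallsetminus\{0\}$,
\[
\max_{\kk\ne0}\ \dist\big(\langle\h,\Phi_n\rangle_\kk,\ n^{|\kk|/2}\Z\big)\to\infty .
\]
\end{defn}

\subsection{Equidistribution for arbitrary sparsity}

Our first result has no growth condition and no exceptional set of rotations.

\begin{thm}\label{thm:equi}
The measures $\mu_{n,U}$ equidistribute for every cap $U$ if and only if $\{\Phi_n\}$ is non-resonant.
\end{thm}

\begin{example*}
The map $\Phi_n(\xi)=\rho_n(\xi_1\xi_2,\xi_1\xi_3,\xi_2\xi_3)$ parametrizes a dilated Steiner surface. The sample is sparse on it once $\rho_n$ exceeds $n^{1/4+o(1)}$. However fast $\rho_n$ grows, the sequence is non-resonant exactly when $\dist(h\rho_n,n\Z)\to\infty$ for every integer $h\ge1$.
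\end{example*}

\subsection{Weyl sums on the sphere}

Theorem \ref{thm:equi} follows from the next estimate, which is our main result.

\begin{thm}\label{thm:weyl}
For every $D\ge1$ there are $c,C>0$ such that the following holds for all sufficiently large admissible $n$. Let $P$ be a reduced real polynomial of degree at most $D$, and suppose that
\[
\Big|\frac1{\#\X_n}\sum_{\x\in\X_n}e^{2\pi iP(\x)}\Big|\ge\delta,\qquad \exp\Big(-\frac{c\log n}{\log\log n}\Big)\le\delta\le\frac12 .
\]
Then there is an integer $1\le M\le\delta^{-C}$ such that
\[
\dist(MP_\kk,\Z)\le\delta^{-C}n^{-|\kk|/2}\qquad\text{for all }\kk\ne0 .
\]
\end{thm}

The conclusion is the classical one for Weyl sums over a cube of side $\sqrt n$, although $\X_n$ contains only about $n^{1/2}$ of the $n^{3/2}$ points of such a cube. In particular, Weyl's equidistribution theorem holds on the sphere.

\begin{cor}\label{cor:weyl}
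Let $P$ be a fixed reduced polynomial with $P_\kk$ irrational for some $\kk\neq0$. Then the values $P(\x)$, $\x\in\X_n$, equidistribute modulo one. If this coefficient is not a Liouville number, their discrepancy is $O_P(\exp(-c\log n/\log\log n))$, where $c>0$ depends only on $\deg P$.
\end{cor}

\begin{rem*}
We use the recent zero-free half-plane for Dirichlet $L$-functions \cite{OAI}. It enters only through the count of split primes in Lemma \ref{lem:primes}. The rest of the proof applies to every large admissible $n$ for which that count holds.
\end{rem*}

\subsection{Proof ideas and organization of the paper}

Following Linnik, we let ideals of $\Z[\sqrt{-n}]$ permute $\X$ by rational rotations. We write $P(\x)$ as a linear functional of a vector $v(\x)$ that is equivariant under rotations, and we study the integer part of $v(\x)$ modulo many primes $q$.

Suppose that the Weyl sum is large. Averaging over the divisors of one ideal shows that, on a large subset of $\X$, one coordinate of $\lfloor v(\x)\rfloor$ modulo $q$ is often predicted by a function of $\x$ modulo $q$. Equivariance then forces the predicting function to have many approximate affine symmetries, and many of these send a common point to a common point. As this happens for many $q$, it happens over $\Q$, and a rational approximation to the coefficients results.

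The principle that a predictable fibre must be algebraic comes from measure rigidity \cite{EL}, although we use no measure classification. Averages over many small split primes, combined with Duke's theorem in the level aspect, also appear in \cite{BBR,SEP}. Our passage from many primes to $\Q$ rests on the idea of Gallagher's larger sieve \cite{Ga}. Approximate groups are used in the manner of Bourgain and Gamburd \cite{BG}, and sets of approximate symmetries are studied in \cite{Mu}.

\begin{itemize}
\item Section \ref{sec:prelim} collects the arithmetic input.
\item Section \ref{sec:weyl} proves Theorem \ref{thm:weyl}, using a lemma on finite groups from Appendix \ref{app}.
\item Section \ref{sec:equi} deduces Theorem \ref{thm:equi} and Corollary \ref{cor:weyl}.
\end{itemize}

\subsubsection*{Notational conventions}
\begin{itemize}
\item $e(t)=e^{2\pi it}$, and $\omega(m)$ is the number of primes dividing $m$.
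\item $\E$ and $\PP$ refer to the uniform measure on a finite set. Unless stated otherwise, $\x$ and $\y$ range over $\X$.
\item The positive constants $c,C$ may change from line to line. They and all implied constants depend only on $D$, and $n$ is large in terms of $D$.
\item $G=\mathrm{SO}_3$ is the special orthogonal group of $x_1^2+x_2^2+x_3^2$.
\end{itemize}

\section{Preliminaries}\label{sec:prelim}

A prime $p\nmid2n$ is \emph{split} if $-n$ is a square modulo $p$. Let $\cP(X)$ be the set of split primes in $(X,2X]$.

\begin{lem}\label{lem:primes}
If $X\ge(\log n)^{20}$, then $\#\cP(X)\ge X/(3\log X)$.
\end{lem}

\begin{proof}
By \cite[Theorem 1.1]{OAI}, no Dirichlet $L$-function vanishes in $\Re s>7/8$. The explicit formula then gives $\sum_{p\le X}\big(\frac{-4n}p\big)\log p\ll X^{7/8}\log^2(nX)$. This is $o(X)$ in our range, and the lemma follows from the prime number theorem.
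\end{proof}

\subsection{Linnik's action}

We recall a classical construction \cite{Li,EMV}. Let $\cO$ be the Hurwitz order, identify $\Z^3$ with its pure quaternions, and put $\Ad(\eta)\x=\eta\x\eta^{-1}$. Every left ideal of odd norm has a generator $\eta\equiv1\pmod{2\cO}$, unique up to sign. For odd squarefree $m$ let
\[
\Gamma_m=\{\Ad(\eta):\eta\in\cO,\ \eta\equiv1 \bmod 2\cO,\ \Nr\eta=m\}.
\]
If $\gamma\in\Gamma_m$, then $m\gamma$ is an integer matrix.

For odd $p$ we have $\cO_p\cong M_2(\Z_p)$. This identifies $\Z_p^3$ with the matrices of trace zero, isotropic vectors with nilpotent matrices, and $G(\Z_p)$ with $\mathrm{PGL}_2(\Z_p)$. By taking kernels, we identify the $p+1$ isotropic lines of $\F_p^3$ with the lines of $\F_p^2$. The map $\Ad(\eta)\mapsto(\ker(\eta\bmod p))_{p\mid m}$ is a bijection from $\Gamma_m$ to the set of tuples of lines.

Let $\fa\subset\Z[\sqrt{-n}]$ be a product of prime ideals above split primes, and let $\x\in\X$. The image of $\fa$ under $\sqrt{-n}\mapsto\x$ generates a left ideal $\cO\eta$, with $\eta\equiv1\bmod 2\cO$ and $\Nr\eta=\Nr\fa$. Put
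\[
\gamma_\fa(\x)=\Ad(\eta),\qquad \fa\x=\gamma_\fa(\x)\x .
\]
Since $\cO\eta\x\subset\cO\eta$, the vector $\fa\x$ is integral. It is primitive because $\Nr\fa$ is prime to $n$. For $\fp=(p,\sqrt{-n}-\nu)$, let $w_\fp(\x)$ be the $\nu$-eigenline of $\x$ modulo $p$. If we choose $\cO_p\cong M_2(\Z_p)$ so that $\x=\diag(\nu,-\nu)$ with $\nu\in\Z_p$, then
\begin{equation}\label{eq:local}
\gamma_\fp(\x)\in G(\Z_p)\Ad(\diag(p,1)).
\end{equation}
The definitions give the following properties.
\begin{enumerate}
\item[(L1)] $\gamma_{\fa\fb}(\x)=\gamma_\fa(\fb\x)\gamma_\fb(\x)$, and $\gamma_\fa=1$ if $\fa$ is generated by an integer. Hence $\fa$ permutes $\X$, with inverse $\bar\fa$.
\item[(L2)] Let $m$ be a product of distinct split primes. If $\Nr\fa=m$, then $\gamma_\fa(\x)$ is the element of $\Gamma_m$ attached to $(w_\fp(\x))_{\fp\mid\fa}$. For $\gamma\in\Gamma_m$, the vector $\gamma\x$ is integral if and only if $\x$ preserves all the lines attached to $\gamma$. In that case $\gamma=\gamma_\fa(\x)$ for exactly one of the $2^{\omega(m)}$ ideals of norm $m$.
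\item[(L3)] If $p\nmid\Nr\fa$, then $w_\fp(\fa\x)=\gamma_\fa(\x)w_\fp(\x)$.
\end{enumerate}
Above each split prime $p$ or $q$ we fix a prime ideal $\fp$ or $\fq$, and we write $w_p=w_\fp$.

\subsection{Equidistribution of lines and of rotations}

\begin{lem}\label{lem:duke}
There is an absolute constant $\kappa>0$ such that, if $m\le n^\kappa$ is a product of distinct split primes and $\gamma\in\Gamma_m$, then
\[
\PP_\x(\gamma\x\in\Z^3)=(1+O(n^{-\kappa}))\prod_{p\mid m}\frac2{p+1}.
\]
\end{lem}

\begin{proof}
Let $\Lambda=\Z^3\cap\gamma^{-1}\Z^3$. At $p\mid m$ its quadratic form is $-a^2-pbc$, so it has level $4m$. Since $m$ is squarefree, its genus and its spinor genus have the same theta series \cite{SP}. We use the Iwaniec--Duke bound with polynomial dependence on the level (\cite[Theorem 1]{Wa1} and \cite[Lemma 14]{Wa2}). For $4\nmid n'$ and $(n',m)=1$, it says that the representation numbers satisfy
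\[
r(n',\Lambda)=r(n',\operatorname{gen}\Lambda)+O\big(m^{O(1)}n'^{\,1/2-1/29}\big).
\]
Take $n'=n/g^2$. For $p\mid m$, the solutions of $|\x|^2\equiv n'$ modulo $p$ correspond to ordered pairs of distinct eigenlines. A proportion $2/(p+1)$ of them preserve a given line. Siegel's formula therefore gives $r(n',\operatorname{gen}\Lambda)=r(n',\Z^3)\prod_{p\mid m}2/(p+1)$. Now sum over $g^2\mid n$ with weight $\mu(g)$, and use $\#\X=n^{1/2+o(1)}$.
\end{proof}

For $M\ge1$, let $K_M\subset G(\Z/M\Z)$ be the image of $\{\eta\in\widehat\cO^\times:\eta\equiv1\bmod2\}$. Let $K_M^1$ be the image of the elements of norm one in this group. Then $K^1_M$ is normal in $K_M$, and $\#K_M\le M^4$. If $M$ is odd, then $K_M=G(\Z/M\Z)$ and $K^1_M$ has index $2^{\omega(M)}$.

For $p\nmid2M$, define $T_pF(u)=\E_{\gamma\in\Gamma_p}F(\gamma u)$ on $L^2(K_M\times G(\R))$. Deligne's bound and the Jacquet--Langlands correspondence (see \cite{Lu}) give
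\begin{equation}\label{eq:ram}
\|T_pF\|_2\le2p^{-1/2}\|F\|_2
\end{equation}
whenever $F$ is orthogonal to the functions invariant under $K^1_M\times G(\R)$. Applying $\prod_{p\mid m}T_p$ to the indicator of a point of $K_M$, we get, for squarefree $m$ prime to $2M$,
\begin{equation}\label{eq:hecke}
\PP_{\gamma\in\Gamma_m}(\gamma\equiv u\bmod M)\le\frac1{\#K_M^1}+\prod_{p\mid m}\frac2{\sqrt p}\qquad(u\in K_M).
\end{equation}

\subsection{Harmonic polynomials}

For $1\le\ell\le D$ and a ring $A$, let $V_\ell(A)$ be the part of degree $\ell$ of $A[w_1,w_2,w_3]/(w_1^2+w_2^2+w_3^2)$. The group $G(A)$ acts by $(\gamma\zeta)(\w)=\zeta(\gamma^{-1}\w)$. The reduced monomials form a basis $e_{\ell,1},\dots,e_{\ell,2\ell+1}$, and integer parts and norms will refer to this basis. Put
\[
Z_\ell(\x)=\langle\x,\w\rangle^\ell=\sum_iY_{\ell,i}(\x)\,e_{\ell,i}.
\]
Then $Z_\ell(\gamma\x)=\gamma Z_\ell(\x)$. The $Y_{\ell,i}$ are harmonic and have integer coefficients. Since $V_\ell(\R)$ is irreducible, they form a basis of the harmonic forms of degree $\ell$. Evaluating $Z_\ell(\x)$ at isotropic vectors such as $(1,\sqrt{-1},0)$ gives the numbers $(x_j\pm\sqrt{-1}\,x_k)^\ell$ with $j\ne k$. Hence for $\x\in\X$,
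\begin{equation}\label{eq:content}
|Z_\ell(\x)|\asymp n^{\ell/2},\qquad \gcd\nolimits_i Y_{\ell,i}(\x)\ \text{ divides }\ 2^\ell .
\end{equation}
Let $L_\s$ denote the action on $V_\ell$ of the infinitesimal rotation $\w\mapsto\s\times\w$.

For odd $p$, we parametrize the nilpotent matrices by $\left(\begin{smallmatrix}-st&s^2\\-t^2&st\end{smallmatrix}\right)$, which has kernel $(s,t)$. This identifies $V_\ell(\Z_p)$ and $V_\ell(\F_p)$ with binary forms of degree $2\ell$.

\begin{lem}\label{lem:weights}
Let $\y\in\X$ and $\zeta\in V_\ell(\Z)$. Consider the split primes $p$ for which $\gamma_\fp(\y)\zeta\in V_\ell(\Z_p)$.
\begin{enumerate}
\item[(a)] For each such $p$, the form $\zeta\bmod p$ vanishes on $w_p(\y)$.
\item[(b)] If there are more than $C\log(n+|\zeta|)$ such primes, then $\zeta\in\Q\, Z_\ell(\y)$.
\end{enumerate}
\end{lem}

\begin{proof}
In the coordinates of \eqref{eq:local}, write $\zeta=\sum_{|j|\le\ell}a_js^{\ell+j}t^{\ell-j}$. The element $\Ad(\diag(p,1))$ multiplies $a_j$ by $p^{-j}$. Hence $p\mid a_j$ for all $j\ge1$. The case $j=\ell$ is (a).

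For (b), note that these monomials are eigenvectors of $L_\y$, with eigenvalues $j\nu$ up to a common sign. For $0<|j|\le\ell$ put
\[
\zeta_j=\prod_{|i|\le\ell,\ i\ne j}(L_\y-i\sqrt{-n})\,\zeta\in V_\ell(\Z[\sqrt{-n}]).
\]
Under one of the two maps $\sqrt{-n}\mapsto\pm\nu$, this vector is divisible by $a_{|j|}$. So $p$ divides the norm of each coordinate of $\zeta_j$. These norms are at most $(n+|\zeta|)^{O(1)}$, so they vanish if there are enough primes $p$. Thus $\zeta\in\ker L_\y$, and this kernel is the line spanned by $Z_\ell(\y)$.
\end{proof}

Let $\bV=\bigoplus_{\ell,i}V_\ell$, with one summand for each pair $1\le\ell\le D$, $1\le i\le2\ell+1$. For $b\in\bV$, let $\lambda(b)$ be the sum over $(\ell,i)$ of the $e_{\ell,i}$-coordinate of the component $b_{\ell,i}$. By Schur orthogonality, $u\mapsto\lambda(ub)$ is non-constant on $G(\R)$ for every non-zero $b\in\bV(\R)$.

\begin{lem}\label{lem:complete}
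For $M\ge1$, $b\in\bV(\Z)$ and every coset $K'$ of $K_M^1$ in $K_M$,
\[
\E_{u\in K'}\,e(\lambda(ub)/M)\ll(M/\gcd(M,b))^{-c}.
\]
\end{lem}

\begin{proof}
We may assume that $K'=K^1_M$ and $\gcd(M,b)=1$. By the Chinese remainder theorem and the bound $C^{\omega(M)}\le M^{o(1)}$, we may also assume that $M=p^j$ is a large prime power. Write $u=\Ad(\eta)$, where $\eta$ is a Haar random unit of $\cO_p$ of square norm, congruent to $1$ modulo $2$ if $p=2$. These units have measure $\gg1$ in $\cO_p$.

For $\s\in\Z_p^3$, the function $\Psi_\s(\eta)=(\Nr\eta)^D\lambda(L_\s ub)$ is a polynomial of degree $2D$ in $\eta$. Let $\s$ run over the standard basis. The coefficients of the three resulting polynomials are obtained from $b$ by a fixed integer matrix. This matrix is injective, since $\lambda(ub)$ is constant if all three vanish. So some coefficient has $p$-adic absolute value $\gg1$. Fix an $\s$ with this property. For odd $p$ we take $\s$ isotropic, which is possible because isotropic vectors span $\Z_p^3$. The standard bound for small values of a $p$-adic polynomial (Lagrange interpolation, one variable at a time) gives
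\begin{equation}\label{eq:small}
\PP\big(p^k\mid\lambda(L_\s ub)\big)\ll p^{-ck}\qquad(k\ge1).
\end{equation}

Suppose that $j\ge2$, and put $i=\lceil j/2\rceil$. The rotation $\Ad(1+tp^i\s)$ lies in $K_M^1$ and acts as $1+2tp^iL_\s$ modulo $M$. Multiply $u$ on the left by it and average over $t$. Only those $u$ with $p^{j-i}\mid2\lambda(L_\s ub)$ contribute, and \eqref{eq:small} applies.

If $j=1$, multiply by $\Ad(1+t\s)\in K^1_p$ instead. The phase becomes a polynomial in $t$ of degree at most $2D$, with linear coefficient $2\lambda(L_\s ub)$. Weil's bound and \eqref{eq:small} finish the proof.
\end{proof}

\section{Proof of Theorem \ref{thm:weyl}}\label{sec:weyl}

On the sphere $|\x|^2=n$, the polynomial $P$ equals a constant plus $\sum_{\ell,i}\alpha_{\ell,i}Y_{\ell,i}$. Changing $P$ by a constant or by an integer polynomial affects neither the hypothesis nor the conclusion. So we assume that the constant is zero and that $\alpha_{\ell,i}\in[0,1)$. Put
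\[
v(\x)=(\alpha_{\ell,i}Z_\ell(\x))_{\ell,i}\in\bV(\R),\qquad f(\x)=e(P(\x))=e(\lambda(v(\x))),\qquad S=\E_\x f(\x).
\]
Note that $v(\gamma\x)=\gamma v(\x)$.

Choose $\epsilon>0$ small in terms of $D$, and then $\theta>0$ small in terms of $D$ and $\epsilon$. The exponents $c,C$ in the three propositions below and in their proofs do not depend on these choices. Put
\[
B=n^{\kappa/100},\quad H=n^{\theta},\quad R=n^{\theta^2},\quad Y=\exp\Big(\frac{\theta^4\log n}{\log\log n}\Big),\quad \tau=Y^{-\epsilon},\quad \cQ=\cP(Y).
\]
Let $\mathcal F_{\ell,q}$ be the space of all $\F_q$-valued functions on the non-zero isotropic vectors of $\F_q^3$ that are homogeneous of degree $\ell$. It contains $V_\ell(\F_q)$.

\begin{defn}
Let $\alpha\in[0,1)$ and $z(\y)=\lfloor\alpha Z_\ell(\y)\rfloor\in V_\ell(\Z)$. A function $F_q\in\mathcal F_{\ell,q}$ \emph{predicts} $\y$ if it agrees with $z(\y)\bmod q$ on the line $w_q(\y)$. We call $\alpha$ \emph{$\ell$-predictable} if there are functions $F_q$, $q\in\cQ$, and a set $\cY\subset\X$ of density at least $1/R$, such that every $\y\in\cY$ is predicted by at least $\tau\,\#\cQ$ of the $F_q$.
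\end{defn}

\begin{prop}\label{prop:predict}
If $|S|\ge\tau^{1/5}$, then every $\alpha_{\ell,i}$ is $\ell$-predictable.
\end{prop}

\begin{prop}\label{prop:rigid}
If $\alpha$ is $\ell$-predictable, then $\dist(N\alpha,\Z)\le H^Cn^{-\ell/2}$ for some integer $1\le N\le H^C$.
\end{prop}

\begin{prop}\label{prop:major}
Suppose that $\alpha_{\ell,i}=a_{\ell,i}/M+\beta_{\ell,i}n^{-\ell/2}$, where $M$ and the integers $a_{\ell,i}$ have no common factor. Suppose that $1\le M\le B$ and $\beta=\max|\beta_{\ell,i}|\le B$. Then $S\ll(M(1+\beta))^{-c}+B^{-1}$.
\end{prop}

\begin{proof}[Proof that the propositions yield Theorem \ref{thm:weyl}]
Take the constant $c$ of the theorem to be $\epsilon\theta^4/5$, so that $|S|\ge\delta\ge\tau^{1/5}$. By Propositions \ref{prop:predict} and \ref{prop:rigid}, the hypothesis of Proposition \ref{prop:major} holds with $M,\beta\le H^C\le B$. Since $B^{-1}=o(\delta)$, we obtain $M(1+\beta)\le\delta^{-C}$.

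On the sphere, reduce $\sum a_{\ell,i}Y_{\ell,i}$ to $P'$ and $\sum\beta_{\ell,i}Y_{\ell,i}(\x/\sqrt n)$ to $\Theta$. Then $P=P'/M+\Theta$, and $P'$ has integer coefficients. The reduced polynomial $\Theta(\sqrt n\,\xi)$ is $O(\beta)$ on $S^2$, so its coefficients are $O(\beta)$. Hence $\dist(MP_\kk,\Z)\ll M\beta n^{-|\kk|/2}$.
\end{proof}

\subsection{Proof of Proposition \ref{prop:predict}}

In this proof $\delta=\tau^{1/5}$. Let $m=\lfloor\theta^3\log n/\log\log n\rfloor$, and let $Q$ be a product of $m$ distinct primes from $\cP((\log n)^{20})$. Then $Q\le n^{21\theta^3}$. The ideals $\fa,\fa'$ will range over the divisors of $\prod_{p\mid Q}\fp$. Put $f^*(\x)=\E_\fa f(\fa\x)$. By (L1) we have $\E_\x f^*(\x)=S$, so
\begin{equation}\label{eq:large}
\PP_\x(|f^*(\x)|\ge\delta/2)\ge\delta/2 .
\end{equation}

\emph{Step 1: the rotations $\gamma_\fa(\x)$ are spread out modulo $q^D$.}
Fix $q\in\cQ$ and put $M=q^D$. Define
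\[
\Delta(\x)=\#K_M\cdot\PP_{\fa,\fa'}\big(\gamma_\fa(\x)\equiv\gamma_{\fa'}(\x)\bmod M\big).
\]
By (L1), $\gamma_\fa(\x)\gamma_{\fa'}(\x)^{-1}=\gamma_\fc(\fa'\x)$, where $\fc=\fa\bar\fa'/\Nr\gcd(\fa,\fa')$. The norm $r$ of $\fc$ is a uniformly random divisor of $Q$. Given $r$, the ideal $\fc$ is uniform among the ideals of norm $r$. The point $\fa'\x$ is uniform in $\X$ and independent of $\fc$. So by (L2) and Lemma \ref{lem:duke}, the law of $\gamma_\fc(\fa'\x)$ given $r$ is at most twice the uniform measure on $\Gamma_r$. By \eqref{eq:hecke},
\[
\E_\x\Delta(\x)\le4+2M^4\prod_{p\mid Q}\Big(\frac12+\frac1{\sqrt p}\Big)\le4+2(2Y)^{4D}(2/3)^m\le6 .
\]
Call $\y$ \emph{$q$-good} if $|f^*(\fq\y)|\ge\delta/2$ and $\Delta(\fq\y)\le24/\delta$. By \eqref{eq:large} and Markov's inequality, the $q$-good points have density at least $\delta/4$.

\emph{Step 2: short lists.}
Divide the unit cube of $\bV(\R)$ into cubes of side about $c\delta$, with $c$ small. The \emph{label} of $\y$ consists of
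\[
\y\bmod Q,\qquad \lfloor v(\y)\rfloor\bmod Q^D,\qquad\text{the small cube containing } v(\y)-\lfloor v(\y)\rfloor .
\]
It does not depend on $q$. The number of labels is at most $(Q/\delta)^C\le\tau R$.

Fix $q$, a label and an isotropic line $w$ modulo $q$. Consider the $q$-good points $\y$ that have this label and satisfy $w_q(\y)=w$. We claim that, as $\y$ varies, each component of $\lfloor v(\y)\rfloor\bmod q$ has only $O(\delta^{-3})$ different restrictions to $w$.

Let $\y_0$ be one of these points. By (L2), the rotations $\gamma_0=\gamma_\fq(\y)$ and $\gamma_{\fa\fq}(\y)$ are the same for all our points $\y$. Hence so is $u_\fa=\gamma_\fa(\fq\y)=\gamma_{\fa\fq}(\y)\gamma_0^{-1}$. Put
\[
b(\y)=M\gamma_0\big(\lfloor v(\y)\rfloor-\lfloor v(\y_0)\rfloor\big)\in Q^D\bV(\Z).
\]
Then $u_\fa b(\y)$ is integral. The fractional parts of $v(\y)$ and $v(\y_0)$ lie in the same small cube, and rotations act boundedly. Therefore
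\[
\big|f(\fa\fq\y)-f(\fa\fq\y_0)\,e(\lambda(u_\fa b(\y))/M)\big|\le\delta/4 .
\]
For $u\in K_M$ define $W(u)=\#K_M\cdot\E_\fa f(\fa\fq\y_0)1_{u_\fa\equiv u}$. Since $\y$ and $\y_0$ are $q$-good,
\[
\big|\E_{u\in K_M}W(u)e(\lambda(ub(\y))/M)\big|\ge\delta/4,\qquad \E_{u\in K_M}|W(u)|^2\le\Delta(\fq\y_0)\le24/\delta .
\]
Suppose that $b(\y)$ takes $J$ values modulo $M$. By Lemma \ref{lem:complete}, the corresponding functions $e(\lambda(ub)/M)$ have pairwise inner products $O(q^{-c})$. The Cauchy--Schwarz inequality gives
\[
(J\delta/4)^2\le(24/\delta)(J+CJ^2q^{-c}).
\]
As $\epsilon$ is small, $q^{-c}=o(\delta^3)$, and so $J\ll\delta^{-3}$.

If $b(\y)\equiv b(\y')\bmod M$, then $\gamma_0(\lfloor v(\y)\rfloor-\lfloor v(\y')\rfloor)$ is integral. By Lemma \ref{lem:weights}(a), the components of $\lfloor v(\y)\rfloor$ and $\lfloor v(\y')\rfloor$ then agree on $w$ modulo $q$. This proves the claim.

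\emph{Step 3: choice of the predictors.}
Fix $(\ell,i)$. For each label and each $q$, define $F_q$ on each line $w$ to be the most frequent restriction of the $(\ell,i)$-component found in Step 2, or zero if there is none. With probability $\gg\delta^4$ in $(\y,q)$, the point $\y$ is predicted by the function $F_q$ belonging to its label. This probability exceeds $2\delta^5=2\tau$. Hence a proportion at least $\tau$ of all points are predicted for at least $\tau\,\#\cQ$ primes. Those with the most frequent label form a set $\cY$ of density at least $1/R$. \qed

\subsection{Proof of Proposition \ref{prop:rigid}}

Write $V=V_\ell$ and $Z=Z_\ell$. An element $h=(E,\gamma)$ of $V\rtimes G$ acts on $V$ by $h\zeta=\gamma\zeta+E$. Over $\F_q$ it acts on $\mathcal F_{\ell,q}$ by the same formula. Let $\agr(F,F')$ be the set of isotropic lines on which $F$ and $F'$ agree, so that $\agr(hF,hF')=\gamma\agr(F,F')$. Put
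\[
\Sym_\sigma(F)=\{h\in V(\F_q)\rtimes G(\F_q):\#\agr(hF,F)\ge\sigma(q+1)\}.
\]
The following lemma is proved in Appendix \ref{app}.

\begin{lem}\label{lem:sym}
Let $0<\sigma\le1/2$, let $q\ge\sigma^{-C}$ be prime, and let $F\in\mathcal F_{\ell,q}$. Apart from at most $\sigma\,\#G(\F_q)$ elements, $\Sym_\sigma(F)$ is covered by at most $\sigma^{-C}$ sets of the form $\{h:ha=a'\}$ with $a,a'\in V(\F_q)$.
\end{lem}

We also need a moment bound. Suppose that events $A_q$, $q\in\cQ$, satisfy $\PP(\bigcap_{q\in I}A_q)\le16(2\sigma)^{\#I}$ whenever $\#I\le k$. Then
\begin{equation}\label{eq:moment}
\E\big(\E_q1_{A_q}\big)^k\le16\,(2\sigma+k/\#\cQ)^k .
\end{equation}
To see this, expand the power and choose the $k$ primes one at a time. Each repeats an earlier one with probability at most $k/\#\cQ$, and otherwise contributes a factor $2\sigma$. From now on $\sigma=\tau^4$.

\emph{Step 1: a random affine map.}
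Choose $(\x,p,p')$ uniformly in $\X\times\cP(H)^2$, and put $\y=\fp\x$ and $\y'=\fp'\x$. Let $\rho(\x)=\PP_p(\fp\x\in\cY)$. Let $\rho_q(\x)$ be the probability that $\fp\x$ lies in $\cY$ and is predicted by $F_q$. Then $\E_q\rho_q\ge\tau\rho$, and so
\[
\E_\x\rho^2\ge R^{-2},\qquad \E_\x\E_q\rho_q^2\ge\tau^2\,\E_\x\rho^2 .
\]
Let $\Omega$ be the event that $\y,\y'\in\cY$ and $p\ne p'$. The event $p=p'$ has probability $o(\tau^2R^{-2})$. Hence $\PP(\Omega)\ge R^{-2}/2$, and, conditionally on $\Omega$,
\begin{equation}\label{eq:both}
\PP_{\Omega,q}(F_q\text{ predicts both }\y\text{ and }\y')\ge\tau^2/2 .
\end{equation}
On $\Omega$ put
\[
\gamma=\gamma_{\bar\fp\fp'}(\y)\in\Gamma_{pp'},\qquad E=z(\y')-\gamma z(\y),\qquad h=(E,\gamma).
\]
Thus $\gamma\y=\y'$ and $hz(\y)=z(\y')$. Since $\alpha Z(\y')=\gamma\,\alpha Z(\y)$, the vector $E$ is bounded. Its denominator divides $(pp')^\ell$. Therefore $h$ takes at most $H^C$ values, and it can be reduced modulo every $q\in\cQ$.

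\emph{Step 2: $h$ is often an approximate symmetry.}
If $F_q$ predicts $\y$, then $hF_q$ predicts $\y'$, by (L3). So the event in \eqref{eq:both} implies that $w_q(\y')\in\agr(hF_q,F_q)$.

For a fixed value $h_0$ of $h$, let $A_q(h_0)$ be the event that $h_0\notin\Sym_\sigma(F_q)$ and $w_q(\y')\in\agr(h_0F_q,F_q)$. Let $k$ be the least integer with $\tau^{-k}\ge32R^2H^C$. Then $k\ll\log\log n$, and $(2Y)^k\le H^{O(1)/\epsilon}\le n^\kappa$. Before conditioning on $\Omega$, the point $\y'$ is uniform in $\X$. So (L2) and Lemma \ref{lem:duke} show that \eqref{eq:moment} applies to the events $A_q(h_0)$. Summing over $h_0$ and conditioning on $\Omega$, we get
\[
\E_\Omega\big(\E_q1_{A_q(h)}\big)^k\le32R^2H^C(3\sigma)^k\le(3\tau^3)^k .
\]
Hence $\PP_{\Omega,q}(A_q(h))\le3\tau^3$, and \eqref{eq:both} gives
\begin{equation}\label{eq:sym}
\PP_{\Omega,q}\big(h\in\Sym_\sigma(F_q)\big)\ge\tau^2/3 .
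\end{equation}

\emph{Step 3: a common point modulo $q$.}
Since $\epsilon$ is small, Lemma \ref{lem:sym} applies to each $F_q$. Let $\mathcal B_q\subset G(\F_q)$ be the set of linear parts of the uncovered elements. It has density at most $\sigma$.

Now let $k$ be the least integer with $\tau^{-k}\ge32R^2$. Then $4(2Y)^{4k}\le R^{9/\epsilon}\le H$. For fixed $p\ne p'$ and uniform $\y$, Lemma \ref{lem:duke} shows that the law of $\gamma_{\bar\fp\fp'}(\y)$ is at most $8$ times the uniform measure on $\Gamma_{pp'}$. If $M$ is a product of at most $k$ distinct primes of $\cQ$, then \eqref{eq:hecke} gives
\[
\PP_\y\big(\gamma_{\bar\fp\fp'}(\y)\in\mathcal B_q\text{ for all }q\mid M\big)\le8\Big(\frac1{\#K_M^1}+\frac4H\Big)\prod_{q\mid M}\#\mathcal B_q\le16(2\sigma)^{\omega(M)}.
\]
As in Step 2, \eqref{eq:moment} yields $\PP_{\Omega,q}(\gamma\in\mathcal B_q)\le3\tau^3$. For each $q$ choose the most likely of the covering sets. By \eqref{eq:sym}, we obtain $a_q,a_q'\in V(\F_q)$ with
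\begin{equation}\label{eq:modq}
\PP_{\Omega,q}(ha_q=a_q')\ge\tau^C .
\end{equation}

\emph{Step 4: a common point over $\Q$.}
Let $h_1,\dots,h_t$ be independent copies of $h$, where $t=2\dim V+1$. Consider the linear system
\begin{equation}\label{eq:system}
h_ja=a'\qquad(1\le j\le t)
\end{equation}
in the unknowns $a,a'\in V$. Apply H\"older's inequality to \eqref{eq:modq}. It shows that, with probability at least $\tau^C$, the system is solvable modulo at least $\tau^C\#\cQ\ge Y^{1/2}$ primes of $\cQ$.

In that case the system is solvable over $\Q$. Indeed, after clearing denominators its coefficients are integers of size at most $H^C$. Let $r$ be the rank of its homogeneous part. If the system were inconsistent, the augmented matrix would have a non-zero minor of order $r+1$. This minor has size at most $H^C$, and it is divisible by every prime modulo which the system is solvable. That is impossible, since $Y^{1/2}>C\log H$.

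Let $U_j$ be the set of rational solutions of the first $j$ equations in \eqref{eq:system}, with $U_0=V(\Q)^2$. These affine spaces decrease and $\dim U_0<t$. So if $U_t\neq\emptyset$, then $U_{j-1}=U_j\neq\emptyset$ for some $j$. We can therefore fix $j$ and $h_1,\dots,h_{j-1}$ such that $U_{j-1}=U_j\ne\emptyset$ holds with probability at least $\tau^C$ in $h_j$. By Cramer's rule, $U_{j-1}$ contains a point $(a,a')$ of size at most $H^C$ with a common denominator $N_0\le H^C$. For this fixed point,
\[
\PP_\Omega(ha=a')\ge\tau^C .
\]

\emph{Step 5: conclusion.}
If $ha=a'$, then $\gamma(z(\y)-a)=z(\y')-a'$. So both $\zeta=N_0(z(\y)-a)$ and $\gamma\zeta$ are integral. By (L1), $\gamma\in G(\Z_{p'})\gamma_{\fp'}(\y)$, and hence $\gamma_{\fp'}(\y)\zeta\in V(\Z_{p'})$.

Before conditioning, $(\y,p')$ is uniform in $\X\times\cP(H)$. So there is one point $\y$ for which this integrality holds for at least $\frac12\tau^CR^{-2}\#\cP(H)\ge H^{1/2}$ primes $p'$. Since $|\zeta|\le n^C$, Lemma \ref{lem:weights}(b) gives $\zeta=sZ(\y)$ with $s\in\Q$. By \eqref{eq:content}, $2^\ell s\in\Z$. Finally,
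\[
(N_0\alpha-s)Z(\y)=N_0\big(\alpha Z(\y)-z(\y)+a\big)=O(H^C).
\]
As $|Z(\y)|\asymp n^{\ell/2}$, the proposition holds with $N=2^\ell N_0$. \qed

\subsection{Proof of Proposition \ref{prop:major}}

Partition $\X$ into $O(B^7)$ cells, on each of which $\x\bmod M$ is constant and $\x/\sqrt n$ varies by at most $B^{-2}$. Fix a cell and a point $\x_0$ in it. Put $b=(a_{\ell,i}Z_\ell(\x_0))_{\ell,i}$, and define on $K_M\times G(\R)$ the function
\[
F(u,g)=e\Big(\frac{\lambda(ub)}M+\sum_{\ell,i}\beta_{\ell,i}Y_{\ell,i}(g\x_0/\sqrt n)\Big).
\]
It is $O(B)$-Lipschitz in $g$. Let $p\in\cP(X)$, where $X=n^{\kappa/3}\ge B^{33}$. If $\x$ lies in the cell, $\gamma\in\Gamma_p$ and $\gamma\x\in\Z^3$, then $f(\gamma\x)=F(\gamma,\gamma)+O(1/B)$.

We first bound $m_p=\E_{\gamma\in\Gamma_p}F(\gamma,\gamma)=T_pF(1)$. Write $F=F_1+F_2$, where $F_1$ is the average of $F$ over the cosets of $K_M^1\times G(\R)$. This average is the product of a complete sum and an integral. By \eqref{eq:content} we have $\gcd(M,b)\le2^D$, so the sum is $O(M^{-c})$ by Lemma \ref{lem:complete}. The $Y_{\ell,i}$ embed $S^2$ as an analytic surface that lies in no affine hyperplane. Such a surface has finite type, so smooth measures on it have polynomial Fourier decay \cite[Chapter VIII, \S3.2]{St}. Hence $F_1\ll(M(1+\beta))^{-c}$.

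By \eqref{eq:ram}, $\|T_pF_2\|_2^2\le4/X$. Put $s=|T_pF_2(1)|$. By the Lipschitz bound, $|T_pF_2|\ge s/2$ on a set of measure $\gg M^{-4}(s/B)^3$. Thus $s^5\ll B^7/X$, and
\begin{equation}\label{eq:mp}
m_p\ll(M(1+\beta))^{-c}+1/B .
\end{equation}

For all $\x\in\X$ put
\[
\psi_p(\x)=\frac12\sum_{\gamma\in\Gamma_p}1_{\gamma\x\in\Z^3}\,(F(\gamma,\gamma)-m_p).
\]
By (L2) we have $|\psi_p|\le2$, and on our cell
\begin{equation}\label{eq:cell}
\tfrac12\big(f(\fp\x)+f(\bar\fp\x)\big)=m_p+\psi_p(\x)+O(1/B).
\end{equation}
Let $p\ne p'$, $\gamma\in\Gamma_p$ and $\gamma'\in\Gamma_{p'}$. By (L2) and Lemma \ref{lem:duke} with $m=pp'$, the vectors $\gamma\x$ and $\gamma'\x$ are both integral with probability $4(1+O(n^{-\kappa}))/((p+1)(p'+1))$. The main term does not depend on $\gamma,\gamma'$, so $\E_\x\psi_p\overline{\psi_{p'}}\ll n^{-\kappa}$. Consequently
\[
\E_\x\big|\E_{p\in\cP(X)}\psi_p(\x)\big|^2\ll1/\#\cP(X)+n^{-\kappa}\ll B^{-16}.
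\]
By (L1), the left side of \eqref{eq:cell} has mean $S$ over $\X$. Average \eqref{eq:cell} over $p$ and sum over all cells. The terms $\psi_p$ contribute $O(B^7\cdot B^{-8})$, and \eqref{eq:mp} completes the proof. \qed

\section{Proof of Theorem \ref{thm:equi} and Corollary \ref{cor:weyl}}\label{sec:equi}

\begin{proof}[Proof of Theorem \ref{thm:equi}]
Suppose that $\{\Phi_n\}$ is non-resonant. For $\h\in\Z^d$ and $\s\in\R^3$ consider
\[
\E_\x\,e\big(\langle\h,\Phi_n(\x/\sqrt n)\rangle+\langle\s,\x/\sqrt n\rangle\big).
\]
If $\h=0$, this tends to $\int_{S^2}e(\langle\s,\xi\rangle)\,d\xi$ by \cite{Du,DS}. Let $\h\ne0$, and suppose that the average stays away from zero along a subsequence. By Theorem \ref{thm:weyl}, there is a fixed $M\ge1$ such that
\[
\dist\big(\langle M\h,\Phi_n\rangle_\kk,\ n^{|\kk|/2}\Z\big)\ \text{ is bounded for all }\kk\ne0
\]
along a further subsequence. This contradicts non-resonance, so the average tends to zero. By the Stone--Weierstrass theorem, the pairs $(\x/\sqrt n,\pi(\Phi_n(\x/\sqrt n)))$ equidistribute in $S^2\times\T^d$. Hence $\mu_{n,U}$ equidistributes for every cap $U$.

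Conversely, suppose that non-resonance fails for some $\h$. Then, along a subsequence, $\langle\h,\Phi_n(\x/\sqrt n)\rangle\equiv\Theta_n(\x/\sqrt n)$ modulo one on $\X_n$, where the polynomials $\Theta_n$ have bounded non-constant coefficients. On a sufficiently small fixed cap $U$, each $\Theta_n$ varies by at most $1/20$. The Fourier coefficient of $\mu_{n,U}$ at $\h$ then has absolute value at least $1/2$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:weyl}]
For fixed integers $h,M\ge1$ we have $\dist(MhP_\kk,\Z)>0$. So Theorem \ref{thm:weyl} gives $\E_\x e(hP(\x))\to0$, and Weyl's criterion applies.

Now suppose that $P_\kk$ is not a Liouville number, and take the smallest $\delta$ allowed in Theorem \ref{thm:weyl}. If $h\le1/\delta$ and $M\le\delta^{-C}$, then $Mh=n^{o(1)}$, so $\dist(MhP_\kk,\Z)\ge n^{-o(1)}$. Hence $|\E_\x e(hP(\x))|<\delta$ for all these $h$ once $n$ is large. The Erd\H os--Tur\'an inequality bounds the discrepancy by $O(\delta\log(1/\delta))$.
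\end{proof}

\appendix

\section{Approximate symmetries of functions on a conic}\label{app}

We prove Lemma \ref{lem:sym}. In this appendix $G=\mathrm{PGL}_2(\F_q)$, $G^1=\mathrm{PSL}_2(\F_q)$, $V=V_\ell(\F_q)$, and $\varpi:V\rtimes G\to G$ is the projection. The prime $q$ is large in terms of $\ell$, so $V$ is a non-trivial irreducible $G^1$-module.

\subsection{Needed results on finite groups}

A \emph{$K$-approximate group} is a symmetric set $\cH\ni1$ such that $\cH^2$ is covered by $K$ translates of $\cH$. It satisfies $\#\cH^k\le K^{k-1}\#\cH$.

\begin{enumerate}
\item[(G1)] Let $A$ be a finite subset of a group, and let $K\ge2$. Suppose that $h_1^{-1}h_2=h_3^{-1}h_4$ has at least $(\#A)^3/K$ solutions in $A$. Then there is a $K^{O(1)}$-approximate group of size at most $K^{O(1)}\#A$, one of whose left translates contains at least $K^{-O(1)}\#A$ elements of $A$. This is the non-commutative Balog--Szemer\'edi--Gowers theorem \cite[Theorem 5.4]{Ta}.
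\item[(G2)] Every non-trivial complex representation of $G^1$ has dimension at least $(q-1)/2$. Hence proper subgroups have index greater than $(q-1)/2$. Also, every $A\subset G^1$ of density greater than $((q-1)/2)^{-1/3}$ satisfies $A^3=G^1$, by an argument of Gowers \cite{NP}.
\item[(G3)] $H^1(G^1,V)=0$. Equivalently, a subgroup that $\varpi$ maps isomorphically onto $G^1$ fixes a point of $V$.
\end{enumerate}
For (G3), let $U$ be the upper unipotent subgroup of $G^1$ and $T$ its diagonal subgroup. Since $U$ is a Sylow $q$-subgroup, $H^1(G^1,V)$ embeds in $H^1(U,V)^T$. A generator $u$ of $U$ acts on $V$ by one Jordan block of size $2\ell+1<q$. So $H^1(U,V)\cong V/(u-1)V$ is a line. An element of $T$ that acts on $U$ by the square $t\in\F_q^\times$ acts on this line by $t^{-\ell-1}$. This character is non-trivial when $q>2\ell+3$.

\subsection{Proof of Lemma \ref{lem:sym}}

A non-zero element of $V$ vanishes on at most $2\ell$ isotropic lines. So if $h\ne h'$ have the same linear part, the sets $\agr(hF,F)$ and $\agr(h'F,F)$ share at most $2\ell$ lines. If $k=\lceil2/\sigma\rceil$ elements of $\Sym_\sigma(F)$ had the same linear part, their agreement sets would cover at least $2(q+1)-\ell k^2>q+1$ lines. Hence
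\begin{equation}\label{eq:fibre}
\text{every fibre of $\varpi$ contains at most $2/\sigma$ elements of $\Sym_\sigma(F)$.}
\end{equation}
The same holds with $\sigma^2/2$ in place of $\sigma$.

Let $A\subset\Sym_\sigma(F)$ with $\#A\ge\sigma\,\#G$. We will find $a,a'\in V$ such that $ha=a'$ for at least $\sigma^C\#G$ elements $h\in A$. Since $\#\Sym_\sigma(F)\le2\,\#G/\sigma$, the lemma then follows by removing such sets one at a time.

The sets $\agr(hF,F)$, $h\in A$, have density at least $\sigma$. By the Cauchy--Schwarz inequality, for a proportion at least $\sigma^2/2$ of the pairs $h,h'\in A$ their intersection has density at least $\sigma^2/2$. For these pairs $h^{-1}h'\in\Sym_{\sigma^2/2}(F)$, a set of size at most $4\sigma^{-2}\#G$. By Cauchy--Schwarz again, $h_1^{-1}h_2=h_3^{-1}h_4$ has at least $\sigma^7(\#A)^3/16$ solutions in $A$. So (G1) gives a $\sigma^{-C}$-approximate group $\cH$ and an element $g$ with
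\[
\#\cH\le\sigma^{-C}\#G,\qquad \#(A\cap g\cH)\ge\sigma^C\#G .
\]
Let $A'$ consist of at least half of $A\cap g\cH$, lying over a single coset of $G^1$. Fix $h_0\in A'$. Then $h_0^{-1}A'\subset\cH^2$. By \eqref{eq:fibre}, its projection is a subset of $G^1$ of density at least $\sigma^C$. By (G2), there is a map $\iota:G^1\to\cH^6$ with $\varpi\circ\iota=\mathrm{id}$.

We claim that $\cH^{18}\cap V=\{0\}$. The products $E\,\iota(\gamma)$ with $E\in\cH^{30}\cap V$ and $\gamma\in G^1$ are distinct elements of $\cH^{36}$. Hence
\[
\#(\cH^{30}\cap V)\le\#\cH^{36}/\#G^1\le\sigma^{-C}<(q-1)/2 .
\]
If $0\ne E\in\cH^{18}\cap V$, then conjugation by $\iota(G^1)$ puts the whole $G^1$-orbit of $E$ inside $\cH^{30}\cap V$. By (G2) this orbit has more than $(q-1)/2$ elements, a contradiction.

The claim gives $\iota(\gamma)\iota(\gamma')=\iota(\gamma\gamma')$ for all $\gamma,\gamma'\in G^1$. It also gives $h_0^{-1}A'\subset\iota(G^1)$. By (G3), the group $\iota(G^1)$ fixes a point $a\in V$. Therefore $ha=h_0a$ for every $h\in A'$, as required. \qed

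\end{document}
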